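\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\swapnumbers
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{ntn}[thm]{Notation}
\newtheorem{rmd}[thm]{Reminder}
\newtheorem{ex}[thm]{Example}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Sym}{Sym}
\def\Z{\mathbb Z}
\def\Q{\mathbb Q}
\def\C{\mathbb C}
\def\fa{\mathfrak a}
\def\fm{\mathfrak m}
\def\cC{\mathcal C}
\def\cD{\mathcal D}
\def\cE{\mathcal E}
\def\cG{\mathcal G}
\def\cO{\mathcal O}
\def\cS{\mathcal S}
\def\cV{\mathcal V}
\def\cW{\mathcal W}
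\def\cY{\mathcal Y}
\def\lra{\longrightarrow}

\begin{document}

\title[UNIFORM TEST EXPONENTS]{UNIFORM TEST EXPONENTS FOR TIGHT CLOSURE AND LOG TERMINAL SINGULARITIES}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{Primary 13A35, 13N10, 14B05; Secondary 14E30, 14J60}
\keywords{Prime characteristic, tight closure, test exponent, differential operator, log terminal singularity, finite $F$-representation type.}

\begin{abstract}
A test exponent reduces the infinitely many conditions in the definition of tight closure to a single one. Hochster and Huneke asked whether one exponent can serve for all the ideals of a ring, and Sharp showed that one exponent serves for all the parameter ideals of an equidimensional excellent local ring.

We characterize the rings for which the answer is affirmative. An $F$-finite domain has uniform test exponents if and only if it has a smallest non-zero ideal that is stable under differential operators, and if and only if tight closure commutes with localization for arbitrary modules over its polynomial ring in one variable.

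The main theorem concerns the reductions modulo large primes of a normal $\Q$-Gorenstein complex affine variety: they have a test element with a uniform test exponent if and only if the variety is log terminal. In particular, such a variety is log terminal if a dense set of its reductions have finite $F$-representation type.
\end{abstract}

\maketitle

\setcounter{section}{-1}
\section{\sc Introduction}

Except where we work over $\C$, the letter $R$ stands for an $F$-finite Noetherian domain of prime characteristic $p$, and $q = p^e$ stands for a power of $p$. An element $r$ lies in the {\em tight closure\/} $\fa^*$ of an ideal $\fa$ when some $c \neq 0$ satisfies $cr^q \in \fa^{[q]}$ for all large $q$. A {\em test element\/} is a non-zero $c$ that works, for every $q$, in all such tests for ideals and for finitely generated modules.

Following Hochster and Huneke \cite[Definition 2.2]{HH00}, we call $q_0$ a {\em test exponent\/} for $c$, $\fa$ if the relation $cr^q \in \fa^{[q]}$, for any one $q \geq q_0$, forces $r \in \fa^*$. We allow $c$ to be any non-zero element. The exponent is {\em uniform\/} if it is a test exponent for $c$, $\fa$ for every ideal $\fa$ of $R$.

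Whether test elements have uniform test exponents is the question raised in \cite[Discussion 5.3]{HH00}. R. Y. Sharp \cite{Sharp} proved that, in an equidimensional excellent local ring, one exponent serves for all parameter ideals. For all ideals, Y. Yao \cite{Yao05, YaoU} gave an affirmative answer for rings of finite $F$-representation type and for binomial rings. On the other hand, test exponents make tight closure commute with localization, so the example of H. Brenner and P. Monsky \cite{BM} shows that the answer is sometimes negative. Brenner \cite{Bre} had earlier settled the analogous question for Frobenius closure in the negative.

The purpose of this paper is to determine which rings have uniform test exponents. We begin with an algebraic answer. Below, $\tau(R)$ is the big test ideal, and $D(R) = \bigcup_q \End_{R^q}(R)$ is the ring of differential operators.

\begin{thmA}
The following statements are equivalent:
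\begin{enumerate}
\item every non-zero element of $R$ has a uniform test exponent;
\item some non-zero element of $\tau(R)$ has a uniform test exponent;
\item $\tau(R) \subseteq D(R)c$ for every non-zero $c \in R$;
\item $R$ has a smallest non-zero $D(R)$-stable ideal;
\item tight closure commutes with localization for all modules, finitely generated or not, over the polynomial ring $R[t]$.
\end{enumerate}
\end{thmA}

These conditions hold in a strongly $F$-regular ring, where tight closure is trivial. Our main result says that, in large characteristic, this is the only way in which they can hold.

Let $X = \Spec R$ be a normal complex affine variety. Fix a model $R_A$ of $R$ over a finitely generated $\Z$-subalgebra $A$ of $\C$, and write $R_s$ for its fibre at a closed point $s$ of $\Spec A$. A statement holds {\em for general $s$\/} if it holds at all closed points of a dense open subset. When $A = \Z$, this means `for all large $p$'. We say that $X$ is {\em of klt type\/} if $(X,\Delta)$ is Kawamata log terminal for some $\Delta \geq 0$. For a $\Q$-Gorenstein $X$, this just means that $X$ is log terminal.

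\begin{thmB}
Suppose that $X$ is $\Q$-Gorenstein or, more generally, that the algebra $\bigoplus_{n \geq 0} \cO_X(-nK_X)$ is finitely generated.
\begin{enumerate}
\item If $X$ is of klt type, then, for general $s$, every non-zero element of $R_s$ has a uniform test exponent.
\item If $X$ is not of klt type, then, for general $s$, no non-zero element of $\tau(R_s)$ has a uniform test exponent. When $X$ is $\Q$-Gorenstein, no test element of $R_s$ has one.
\end{enumerate}
\end{thmB}

Part (i) follows from the known strong $F$-regularity of these reductions \cite{Hara, Tak}; the new assertion is part (ii). It implies that $X$ is of klt type as soon as, for a dense set of $s$, the ring $R_s$ has finite $F$-representation type, or is a simple $D(R_s)$-module, or has a module-finite strongly $F$-regular extension. For finite $F$-representation type, the closest earlier results concern graded rings. N. Hara and R. Ohkawa \cite{HO} treated dimension two, and D. Mallory \cite{Mal} treated cones over various Calabi--Yau varieties and over complete intersections of general type. Theorem B needs no grading, and it restricts neither the dimension nor the singular locus.

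Small primes really are exceptional. The surface $x^2+y^3+z^7 = 0$ is not log terminal, but in characteristic $7$ its coordinate ring has a module-finite regular extension, and so it has uniform test exponents. We give no explicit bound for the exceptional primes. We also make no claim that localization fails for {\em finitely generated\/} modules over the rings in Theorem B(ii).

Theorem A is proved in \S\ref{alg}. It continues the study, begun by K. E. Smith \cite{Smith}, of the relation between tight closure and the $D(R)$-module $R$. In \S\ref{log} we give a condition under which no differential operator can lower orders of vanishing. The idea that positivity of the cotangent bundle prevents this is familiar for cones, from \cite{BGG}, \cite{Hsiao} and \cite{Mal}. In \S\ref{app} we verify the condition on the exceptional divisors of a suitable birational model. The orders of the operators are not bounded, so we must control all the tensor powers of a logarithmic cotangent bundle at a single prime. We do this in one way for log canonical singularities and in another way for the rest.

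\section{\sc Test exponents and the ring of differential operators}
\label{alg}

\begin{ntn}
\label{nt}
We write $F^e_*R$ for $R$ regarded as an $R$-module through the $e$-th power of Frobenius. Thus $D(R) = \bigcup_e \End_R(F^e_*R)$. The $D(R)$-submodules of $R$ are ideals, which we call {\em $D$-ideals}.

For an element $u$ of an arbitrary $R$-module $M$, we write $cu^q$ for $c \otimes u \in F^e_*R \otimes_R M$. Then $u \in 0^*_M$ means that $cu^q = 0$ for some $c \neq 0$ and all large $q$. We shall often use the following observation: if an $R$-linear map $F^e_*R \lra F^{e'}_*R$ takes $c$ to $c'$, then $cu^{p^e} = 0$ implies that $c'u^{p^{e'}} = 0$.

Let $\tau(R)$ be the set of all $c \in R$ with this property: for each non-zero $c' \in R$ and all large $k$, some $\varphi \in \Hom_R(F^k_*R,R)$ satisfies $\varphi(c') = c$. It is an ideal, and it maps into $\tau(W^{-1}R)$ for each localization $W^{-1}R$.
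\end{ntn}

The first lemma is a form of the standard construction of test elements in \cite{HH89}.

\begin{lem}
\label{tau}
\begin{enumerate}
\item If $b \neq 0$ and $R_b$ is regular, then a power of $b$ lies in $\tau(R)$. In particular, $\tau(R) \neq 0$.
\item If $c \in \tau(R)$ and $u \in 0^*_M$, then $cu^q = 0$ for every $q$.
\end{enumerate}
\end{lem}

\begin{proof}
(i) The ring $R_b$ is strongly $F$-regular. Hence there are a positive power $d$ of $b$ and a map $\varphi \in \Hom_R(F_*R,R)$ with $\varphi(1) = d$. The map $x \mapsto \varphi(d^{p-2}x)$ fixes $d^2$. On composing $d\varphi$ with its iterates, we obtain, for each $e \geq 1$, a map $\varphi_e \in \Hom_R(F^e_*R,R)$ with $\varphi_e(1) = d^2$. Note that $\varphi_e(d^{p^e}) = d^3$.

Given $c' \neq 0$, some map $F^k_*R \lra R$ takes $c'$ to a power $d^N$. Follow it by multiplication by $d^{p^e-N}$ and then by $\varphi_e$, for any $e \geq 1$ with $p^e \geq N$. This shows that $d^3 \in \tau(R)$.

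(ii) Suppose that $c'u^{q'} = 0$ for all large $q'$, where $c' \neq 0$. For large $k$, choose $\varphi \in \Hom_R(F^k_*R,R)$ with $\varphi(c') = c$, and apply the observation in \ref{nt} to $F^e_*\varphi$.
\end{proof}

\begin{rmk}
\label{big}
The ideal $\tau(R)$ is stable under all maps $F^e_*R \lra R$. Together with Lemma \ref{tau} and \cite[Lemma 2.1]{HT}, this identifies it with the big test ideal. If $R$ is normal and $\Q$-Gorenstein, the big test ideal coincides with the ordinary one, by \cite{AM} (see also \cite[Theorem 1.13]{HY}). In that case, every test element lies in $\tau(R)$.
\end{rmk}

We shall produce differential operators by means of the next lemma, which is well known in the model theory of modules (see \cite{Prest}).

\begin{lem}
\label{pp}
Let $A$ and $B$ be finitely generated $R$-modules, with elements $a \in A$ and $b \in B$. Suppose that $a \otimes u = 0$ in $A \otimes M$ implies that $b \otimes u = 0$ in $B \otimes M$, whenever $M$ is a finitely generated module killed by a power of a maximal ideal and $u \in M$. Then some $R$-linear map $A \lra B$ takes $a$ to $b$.
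\end{lem}

\begin{proof}
Present $A$ as the cokernel of an $n \times m$ matrix $(\alpha_{ij})$, and let $(v_i) \in R^n$ represent $a$. Let $M$ have generators $u, y_1, \ldots, y_m$ and relations $v_iu = \sum_j \alpha_{ij}y_j$ for $1 \leq i \leq n$. Then $a \otimes u = 0$. Apply the hypothesis to $M/\fm^kM$, for all maximal ideals $\fm$ and all $k$. By Krull's Intersection Theorem, $b \otimes u = 0$ in $B \otimes M$.

In terms of the presentation of $M$, this says that there are $z_1, \ldots, z_n \in B$ with $\sum_i v_iz_i = b$ and $\sum_i \alpha_{ij}z_i = 0$ for all $j$. The $z_i$ define the required map.
\end{proof}

To apply Lemma \ref{pp}, we must pass from ideals to modules.

\begin{lem}
\label{mod}
Suppose that $c \neq 0$ has a uniform test exponent. Then there is a $q_1$ with the following property. If $M$ is a finitely generated module killed by a power of a maximal ideal $\fm$, and $u \in M$ satisfies $cu^q = 0$ for one $q \geq q_1$, then $u \in 0^*_M$.
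\end{lem}

\begin{proof}
We may assume that $R$ is not a field. Since $R$ is excellent, its normalization $\overline R$ is module-finite, and the height of a prime of $\overline R$ equals that of its contraction. Choose $d \neq 0$ with $d\overline R \subseteq R$. Let $q_1$ be a uniform test exponent for $c$ that exceeds the order of $c$ at every height one prime of $\overline R$.

Suppose that $\fm$ has height one. Then $\overline R \otimes M$ is a direct sum of modules $\overline R/\mathfrak p^k$, where the $\mathfrak p$ are maximal ideals of height one. If $cw^q \in \mathfrak p^{kq}$ with $q \geq q_1$, then $w \in \mathfrak p^k$. Hence $u$ maps to zero in $\overline R \otimes M$, and so $du^Q = 0$ for every power $Q$ of $p$.

Now suppose that $\fm$ has height at least two. Write $M = R^n/N$ with $\fm^kR^n \subseteq N$, and lift $u$ to $R^n$. Choose $x,y \in \fm^k$ that generate an ideal of height two. Let $h : R^n \lra R$ be given by the row
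$$
(x^{n-1},\ x^{n-2}y,\ \ldots,\ y^{n-1}),
$$
let $h^{[Q]}$ be given by the $Q$-th powers of its entries, and put $\fa = h(N)$. From $cu^q \in N^{[q]}$ we obtain $ch(u)^q \in \fa^{[q]}$, so that $h(u) \in \fa^*$. Therefore there is a $c' \neq 0$ such that
$$
c'u^Q \in N^{[Q]} + \ker h^{[Q]} \quad \mbox{for all large } Q.
$$
The elements $x^Q, y^Q$ form a regular sequence in the normal ring $\overline R$. Consequently, every coordinate of an element of $\ker h^{[Q]}$ lies in $(x^Q,y^Q)\overline R$, and
$$
d \ker h^{[Q]} \subseteq (x^Q,y^Q)R^n \subseteq N^{[Q]}.
$$
Thus $dc'u^Q \in N^{[Q]}$ for all large $Q$, as required.
\end{proof}

\begin{lem}
\label{cert}
Suppose that $c \neq 0$ and $\delta(c^p) = c$, where $\delta \in \End_{R^{q_0}}(R)$. If $u$ is an element of any $R$-module $M$ and $cu^q = 0$ for one $q \geq q_0$, then $u \in 0^*_M$.
\end{lem}

\begin{proof}
Frobenius gives $c^pu^{pq} = 0$. Since $\delta$ is $R^{pq}$-linear, it follows that $cu^{pq} = 0$. Now use induction.
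\end{proof}

\begin{proof}[Proof of Theorem A]
(i) $\Rightarrow$ (iii). Let $c \neq 0$ and $c_0 \in \tau(R)$, and take $q \geq q_1$, with $q_1$ as in Lemma \ref{mod}. For the modules considered there, $cu^q = 0$ implies that $u \in 0^*_M$, and so that $c_0u^q = 0$. By Lemma \ref{pp}, an endomorphism of $F^e_*R$ takes $c$ to $c_0$.

(iii) $\Rightarrow$ (iv). The intersection of all the non-zero $D$-ideals contains $\tau(R)$.

(iv) $\Rightarrow$ (ii). Choose a non-zero $c$ that lies in both $\tau(R)$ and the smallest non-zero $D$-ideal. Then $c \in D(R)c^p$, and Lemma \ref{cert} applies.

(ii) $\Rightarrow$ (i). Let $q_0$ be a uniform test exponent for a non-zero $c_0 \in \tau(R)$, and let $c \neq 0$. Some map $F^k_*R \lra R$ takes $c$ to $c_0$. Then $p^kq_0$ is a uniform test exponent for $c$.

For the remaining two implications, use Lemma \ref{tau}(i) to choose a non-zero $c$ in $\tau(R) \cap \tau(R[t])$.

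(iii) $\Rightarrow$ (v). Choose $\delta \in \End_{R^{q_0}}(R)$ with $\delta(c^p) = c$, and let it act on $R[t]$ coefficientwise. Let $M$ be an $R[t]$-module, let $W$ be a multiplicatively closed subset of $R[t] \setminus \{0\}$, and let $u \in M$. If $u/1$ lies in the tight closure of zero in $W^{-1}M$, then $c(u/1)^{q_0} = 0$. Hence $c(wu)^{q_0} = 0$ for some $w \in W$. By Lemma \ref{cert}, applied over $R[t]$, we have $wu \in 0^*_M$. The reverse inclusion always holds.

(v) $\Rightarrow$ (ii). Suppose that $c$ has no uniform test exponent. For each $n \geq 1$, choose $\fa_n$, $r_n \notin \fa_n^*$ and $q_n \geq p^n$ with $cr_n^{q_n} \in \fa_n^{[q_n]}$. There is a $k_0$ such that, for every $k \geq k_0$, some map $F^k_*R \lra R$ fixes $c$. Therefore $cr_n^q \in \fa_n^{[q]}$ for all $q \leq p^{n-k_0}$. Put
$$
M = \prod_{n \geq 1} R[t]/(\fa_n, t^n) \quad \mbox{and} \quad u = (r_n)_n.
$$
As $F^e_*(R[t])$ is finitely presented, its tensor product with $M$ is the product of the modules $R[t]/(\fa_n^{[q]},t^{nq})$. For each $q$, only finitely many components of $cu^q$ are non-zero, so $cu^q$ is killed by a power of $t$. Thus $u/1$ lies in the tight closure of zero in $M_t$.

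By (v), $t^mu \in 0^*_M$ for some $m$, and so $c(t^mu)^q = 0$ for all $q$. The component with $n = m+1$ gives $cr_n^q \in \fa_n^{[q]}$ for all $q$. This is a contradiction.
\end{proof}

We record the known sources of uniform test exponents. Part (ii) is due to Yao \cite{YaoU}.

\begin{lem}
\label{known}
The conditions of Theorem A hold in each of the following cases:
\begin{enumerate}
\item $R$ has a module-finite extension domain $S$ that is strongly $F$-regular;
\item $R$ has finite $F$-representation type;
\item $R$ is a simple $D(R)$-module.
\end{enumerate}
\end{lem}

\begin{proof}
(i) Let $c \neq 0$. For all large $e$, some $S$-linear map $F^e_*S \lra S$ takes $c$ to $1$. For such $e$, the relation $cr^q \in \fa^{[q]}$ gives $r \in \fa S \cap R \subseteq \fa^*$.

(ii) There is a finitely generated module $N$ such that each $F^e_*R$ is a direct summand of a finite direct sum of copies of $N$. Take a non-zero $c \in \tau(R)$. Let $N' \subseteq N$ be generated by the images of $c$ under all the maps $F^e_*R \lra N$, for all $e$. The maps with $e \leq e_0$ suffice, for some $e_0$.

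If $cu^q = 0$ for one sufficiently large $q$, then $cu^{p^e} = 0$ for all $e \leq e_0$, because $c \in \tau(R)$. It follows that $y \otimes u = 0$ in $N \otimes M$ for all $y \in N'$. By the choice of $N$, we then have $cu^{p^e} = 0$ for all $e$.

(iii) Condition (iv) of Theorem A holds.
\end{proof}

\section{\sc Logarithmic differential operators}
\label{log}

In this section, $k$ is an algebraically closed field. We need Deligne--Mumford stacks only to treat quotient singularities as smooth points.

\begin{rmd}
\label{dlog}
Let $\cY$ be a smooth Deligne--Mumford stack over $k$, with a normal crossings divisor $\cE$. \'Etale locally there are coordinates $x_1, \ldots, x_n$ in which $\cE$ is given by $x_1 \cdots x_r = 0$. Let $\cD^m$ be the sheaf of differential operators of order at most $m$ that preserve all the ideals $(x_1^{a_1} \cdots x_r^{a_r})$. This condition depends only on the branches of $\cE$.

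Write an operator in terms of the divided powers $\partial^{[\alpha]}$, and evaluate it on the monomials $x^\alpha$ in order of increasing degree. This shows that $\cD^m$ is a locally free left $\cO_\cY$-module with basis
$$
x_1^{\alpha_1} \cdots x_r^{\alpha_r}\,\partial^{[\alpha]} \qquad (|\alpha| \leq m).
$$
The principal symbols of these operators form the basis dual to the monomials in $dx_1/x_1, \ldots, dx_r/x_r, dx_{r+1}, \ldots, dx_n$. Hence, in any characteristic,
$$
\cD^j/\cD^{j-1} \cong \bigl(\Sym^j \Omega_\cY(\log \cE)\bigr)^\vee,
$$
and this is a subbundle of $T_\cY(-\log \cE)^{\otimes j}$.
\end{rmd}

An open subset $P^\circ$ of a normal projective variety $P$ is {\em big\/} if its complement has codimension at least two. Once an ample divisor on $P$ is fixed, vector bundles on $P^\circ$ have degrees and slopes, which are computed on complete intersection curves in $P^\circ$. We write $\mu_{\max}$ for the largest slope of a non-zero subsheaf.

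\begin{defi}
\label{frame}
Let $X = \Spec R$ be an affine variety over $k$, and let $g \in R$ be a non-zero element with $X_g$ smooth. A {\em frame\/} for $(X,g)$ consists of the following data.
\begin{enumerate}
\item A smooth irreducible Deligne--Mumford stack $\cY$ of finite type, a normal crossings divisor $\cE$ on $\cY$, and a morphism $\pi : \cY \lra X$. We require that $\pi^*g$ vanish on $\cE$, and that $\pi$ be \'etale on $\cY \setminus \cE$ outside a closed subset of codimension at least two.
\item A smooth irreducible closed substack $\cV$ of $\cY$ on which $\pi^*g$ is not identically zero, and such that $\cC = \cE \cap \cV$ is a non-empty reduced divisor. Let $\cC_1, \ldots, \cC_l$ be the components of $\cC$.
\item For each $i$, a normal projective variety $P_i$ with an ample divisor, a smooth big open subset $P_i^\circ$, and a dominant morphism $\psi_i : P_i^\circ \lra \cC_i$.
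\end{enumerate}
The data must satisfy the following negativity condition.
\begin{itemize}
\item[(N)] Each non-zero effective divisor $Z$ on $\cV$ supported on $\cC$ has a component $\cC_i$ with $\deg \psi_i^*\cO_\cV(Z) < 0$.
\end{itemize}
The frame is {\em semipositive\/} if
$$
\mu_{\max}\bigl(\psi_i^*T_\cY(-\log \cE)^{\otimes j}\bigr) \leq 0 \quad \mbox{for all $i$ and all $j \geq 0$.}
$$
\end{defi}

The whole argument turns on the following result.

\begin{thm}
\label{key}
Suppose that $k$ has characteristic $p$ and that $(X,g)$ has a semipositive frame. Then, for every $\delta \in D(R)$ and every $N \geq 0$, the restriction of $\pi^*\delta(g^N)$ to $\cV$ vanishes to order at least $N$ along each $\cC_i$.

Consequently, for each $n$, we have $g^n \notin D(R)g^N$ for all large $N$, and no non-zero element of $\tau(R)$ has a uniform test exponent.
\end{thm}

\begin{proof}
Since $k$ is perfect, $\delta$ is a $k$-linear differential operator of some finite order $m$. It lifts uniquely to the open part of $\cY \setminus \cE$ on which $\pi$ is \'etale. As $\cD^m$ is locally free, the lift extends to a section of $\cD^m$ over $\cY \setminus \cE$. Restricting, we obtain a section $\sigma$ of the vector bundle $\cG = \cD^m|_\cV$ over $\cV \setminus \cC$.

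We claim that $\sigma$ has no poles. Otherwise, let $Z \neq 0$ be its divisor of poles, and choose a component $\cC_i$ of $Z$ as in (N). Regarded as a section of $\cG(Z)$, the section $\sigma$ is regular, and it is non-zero at the generic point of $\cC_i$. As $\psi_i$ is dominant, we obtain a non-zero map
$$
\psi_i^*\cO_\cV(-Z) \lra \psi_i^*\cG.
$$
By \ref{dlog}, the target has a filtration whose quotients are subbundles of the bundles $\psi_i^*T_\cY(-\log \cE)^{\otimes j}$. One of the latter therefore receives a non-zero map from a line bundle of positive degree. This contradicts semipositivity, and the claim is proved.

Now $\pi^*g^N$ is a section of the ideal $\cO_\cY(-N\cE)$, which is preserved by $\cD^m$. Evaluation at $\pi^*g^N$ is thus an $\cO_\cY$-linear map $\cD^m \lra \cO_\cY(-N\cE)$. Its restriction $\cG \lra \cO_\cV(-N\cC)$ takes $\sigma$ to the restriction of $\pi^*\delta(g^N)$. This proves the first assertion.

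The restriction of $\pi^*g^n$ to $\cV$ has finite order along $\cC_1$, and $g^n \notin D(R)g^N$ whenever $N$ exceeds that order. By Lemma \ref{tau}(i), we can take $n$ with $g^n \in \tau(R)$. Hence condition (iii) of Theorem A fails, and so does condition (ii).
\end{proof}

\begin{ex}
Let $P$ be a smooth projective variety of positive dimension and characteristic $p$, with nef cotangent bundle. For instance, $P$ could be an abelian variety or a curve of positive genus. Let $R$ be the section ring of an ample line bundle $L$, and let $g$ be a non-zero homogeneous element of positive degree.

Take $\cY = \cV$ to be the total space of $L^{-1}$, and $\cE = P$ to be its zero section. Condition (N) holds because $L$ is ample. The bundle $\Omega_\cY(\log \cE)|_P$ is an extension of $\cO_P$ by $\Omega_P$, so its tensor powers are nef \cite{Bar}. Thus Theorem \ref{key} applies. In particular, for every $p \neq 3$, no test element of $k[x,y,z]/(x^3+y^3+z^3)$ has a uniform test exponent.
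\end{ex}

Semipositivity comprises infinitely many conditions, so it need not survive reduction modulo $p$. The next lemma gives two criteria for it that do survive. The argument for case (I) is that of V. B. Mehta and A. Ramanathan \cite{MR}.

\begin{lem}
\label{bundles}
Suppose that $k$ has characteristic $p$. Let $P$ be a normal projective variety with a very ample divisor $H$, and let $\cW$ be a vector bundle on a smooth big open subset $P^\circ$. Let $\Gamma \subseteq P^\circ$ be a smooth complete curve that is a complete intersection of members of $|H|$, with $\Gamma = P$ if $\dim P = 1$. Assume one of the following.
\begin{itemize}
\item[(I)] The bundle $\cW|_\Gamma$ is semistable of degree zero, $\Omega_{P^\circ}$ is a subsheaf of $\cW$, and $P$ has a projective resolution that is an isomorphism over $P^\circ$.
\item[(II)] The bundle $\cW|_\Gamma$ is ample.
\end{itemize}
Then $\mu_{\max}\bigl((\cW^\vee)^{\otimes j}\bigr) \leq 0$ for all $j \geq 0$.
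\end{lem}

\begin{proof}
For any vector bundle $\cG$ on $P^\circ$, the inequality $\mu_{\max}(\cG|_\Gamma) \leq 0$ implies that $\mu_{\max}(\cG) \leq 0$. Indeed, the first inequality is an open condition on $\Gamma$ in the irreducible family of such curves. A general member of the family avoids the set, of codimension at least two, where a given saturated subsheaf of $\cG$ fails to be a subbundle.

In case (II), the positive tensor powers of $\cW|_\Gamma$ are ample, by \cite{Bar}, and the result follows.

In case (I), we find that $\cW$ is semistable of slope zero, and hence that $\mu_{\max}(\Omega_{P^\circ}) \leq 0$. Slopes on $P^\circ$ agree with slopes on the resolution with respect to the nef pull-back of $H$. We may therefore use the following two facts from \cite[Theorems 2.7 and 6.1]{Lan}. First, the Harder--Narasimhan factors of $F^{e*}\cW$ are strongly semistable for large $e$. Second, tensor products of strongly semistable sheaves are strongly semistable modulo torsion; this goes back to \cite{RR}. By the second fact, it is enough to show that $\cW$ is strongly semistable.

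Suppose that it is not. There is then a largest $e \geq 1$ for which the Harder--Narasimhan filtration of $F^{e*}\cW$ is not the pull-back of that of $F^{(e-1)*}\cW$. For this $e$, the factors are strongly semistable. By Cartier descent, some step $\cS$ of the filtration is not preserved by the canonical connection. We obtain a non-zero $\cO$-linear map
$$
\cS \otimes (F^{e*}\cW/\cS)^\vee \lra \Omega_{P^\circ}.
$$
By the second fact, every non-zero torsion-free quotient of the source has positive slope. This contradicts $\mu_{\max}(\Omega_{P^\circ}) \leq 0$.
\end{proof}

\section{\sc Applications to reductions from characteristic zero}
\label{app}

We shall construct a frame over $\C$ at a singularity that is not log terminal, and then reduce it modulo $p$. We use the terminology of \cite{Kol}, and we abbreviate `log canonical' to `lc'.

\begin{rmd}
\label{cite}
The following results hold over $\C$. In (i) and (ii), $X$ is a normal quasi-projective $\Q$-Gorenstein variety, $f : Y \lra X$ is projective and birational, and $E$ is the reduced sum of the $f$-exceptional divisors.
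\begin{enumerate}
\item There is an $f$ such that $(Y,E)$ is lc and $K_Y+E$ is $f$-ample \cite[Theorem 1.1]{OX}.
\item If $X$ is lc, there is an $f$ such that $Y$ is $\Q$-factorial, $(Y,E)$ is divisorially log terminal (dlt), and $K_Y+E = f^*K_X$ \cite[Theorem 3.1]{KK}.
\item The underlying variety of a klt pair has quotient singularities outside a closed subset of codimension at least three \cite[\S 9]{GKKP}. A variety with quotient singularities is the coarse space of a smooth Deligne--Mumford stack, its {\em canonical stack}, which is isomorphic to it over the smooth locus \cite[Proposition 2.8]{Vis}.
\item Let $(B,\Delta)$ be a projective lc pair with rational coefficients. Its {\em orbifold cotangent sheaf\/} is defined on any normal finite cover of $B$ whose ramification indices over $\Delta$ are sufficiently divisible. Over a general point of a divisor $\{w = 0\}$ with coefficient $a$ in $\Delta$, it is generated by $w^{-a}dw$ and the differentials of the other coordinates. For reduced $\Delta$, no cover is needed, and the sheaf is $\Omega_B(\log \Delta)$ in codimension one.

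If $K_B+\Delta$ is pseudo-effective, then all torsion-free quotients of this sheaf have non-negative degree with respect to each ample divisor on $B$ \cite[Theorem 2.1]{CP}. If $K_B+\Delta$ is ample, then the sheaf is semistable with respect to $K_B+\Delta$ \cite{GT}.
\item A semistable sheaf on a normal projective variety restricts to a semistable bundle on a general complete intersection curve of large degree \cite{Fle}. A semistable bundle of positive degree on a smooth projective curve is ample \cite{Hart}.
\end{enumerate}
\end{rmd}

\begin{prop}
\label{build}
Let $X = \Spec R$ be a normal complex affine variety. Suppose that there is a morphism $X_1 \lra X$, \'etale in codimension one, where $X_1$ is a normal $\Q$-Gorenstein variety that is not log terminal.

Then, for some $g$, there is a frame for $(X,g)$ with the following property. Each bundle $\psi_i^*\Omega_\cY(\log \cE)$ has a filtration by subbundles in which all quotients but one are trivial. The remaining quotient $\cW_i$ is semistable, and one of the following holds:
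\begin{itemize}
\item[(I)] $\deg \cW_i = 0$ and $\Omega_{P_i^\circ} \subseteq \cW_i$;
\item[(II)] $\deg \cW_i > 0$.
\end{itemize}
\end{prop}

\begin{proof}
We may replace $X_1$ by any affine open subset that is not log terminal.

{\em Step 1: the model.} We construct a projective birational morphism $f : Y \lra X_1$ with reduced exceptional divisor $E \neq 0$, an $f$-ample divisor $H$, and an open subset $Y^\circ$ of $Y$ with quotient singularities. They will have these properties: $E \setminus Y^\circ$ has codimension at least three in $Y$, and the preimage $\cE$ of $E$ in the canonical stack $\cY$ of $Y^\circ$ has normal crossings.

Suppose first that $X_1$ is lc; call this Case I. Shrink $X_1$ and replace it by an index one cover. The cover is \'etale in codimension one, so it is lc and not log terminal, and now $K_{X_1}$ is Cartier. Take $f$ as in \ref{cite}(ii). We have $E \neq 0$, since otherwise $Y$, and with it $X_1$, would be log terminal.

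Consider a codimension two point of $Y$ that lies on $E$. If the dlt pair $(Y,E)$ is not simple normal crossing there, then it is purely log terminal there. It is then transversally a cyclic quotient singularity whose order equals the index of $K_Y+E$ (see \cite[\S 3.3]{Kol}). That index is one. So we can take $Y^\circ$ to be the locus where $Y$ is smooth and $E$ has simple normal crossings, and then $\cY = Y^\circ$. Let $H$ be any $f$-ample divisor.

Suppose next that $X_1$ is not lc; call this Case II. Take $f$ as in \ref{cite}(i), and let $H$ be a Cartier multiple of $K_Y+E$. Write $K_Y+E = f^*K_{X_1} - G$, with $G$ exceptional. As $-G$ is $f$-ample, the negativity lemma shows that $G$ is effective and that its support is the whole exceptional locus, which therefore equals $E$. It is non-empty, because $X_1$ is not lc.

For small $\varepsilon > 0$, the pair $(Y,E-\varepsilon G)$ is klt at each codimension two point of $Y$ lying on $E$. By \ref{cite}(iii), $Y$ has quotient singularities at these points. On the canonical stack, the preimage of $E$ is a reduced divisor that forms an lc pair with a smooth ambient space, so it has normal crossings outside codimension three. Removing the bad loci gives $Y^\circ$.

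In both cases, let $\pi : \cY \lra X$ be the composite morphism. It is \'etale in codimension one on $\cY \setminus \cE$. Choose a non-zero $g \in R$ that vanishes on the singular locus of $X$ and on the image of $E$.

{\em Step 2: the slice.} Shrink $X_1$ so that $W = f(E)$ is irreducible and non-empty, and let $r = \dim W$. Let $X'$ be the intersection of $r$ general hyperplane sections of the affine variety $X_1$. It meets $W$ in a non-empty finite set. Shrinking again, we may assume that $X'$ is irreducible and that $X' \cap W$ is one point $x$.

Put $V = f^{-1}(X')$, and let $\cV$ be its preimage in $\cY$. Bertini's theorem gives the following facts.
\begin{itemize}
\item The variety $V$ is normal, is birational to $X'$, and has dimension $n \geq 2$. The function $g$ does not vanish identically on it.
\item The pair $(V,E|_V)$ is lc, and is dlt in Case I. Also $K_V + E|_V = (K_Y+E)|_V$.
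\item The stack $\cV$ is smooth and transversal to the strata of $\cE$. The morphism $\cV \lra V \cap Y^\circ$ is an isomorphism in codimension one.
\item The set $(E \cap V) \setminus Y^\circ$ has codimension at least three in $V$.
\end{itemize}
The components $E_1, \ldots, E_l$ of $E|_V$ lie over $x$, and so are projective. They correspond to the components $\cC_i$ of $\cC = \cE \cap \cV$.

Let $B_i$ be the normalization of $E_i$, and let $\Delta_i$ be the different on $B_i$. By adjunction, $(B_i,\Delta_i)$ is lc and $K_{B_i}+\Delta_i$ is the pull-back of $K_Y+E$. The normalization $\cC_i^\nu$ of $\cC_i$ is a smooth stack with trivial generic stabilizer, and its coarse space is a big open subset of $B_i$. Let $\cC_i'$ be the divisor cut on $\cC_i^\nu$ by the other branches of $\cC$.

In Case I, put $P_i = B_i$. In Case II, the stack $\cC_i^\nu$ is, in codimension one, obtained from $B_i$ by taking roots of finitely many divisors. Let $P_i$ be a normal finite cover of $B_i$ with sufficiently divisible ramification indices over these divisors. In both cases we obtain a dominant morphism $\psi_i : P_i^\circ \lra \cC_i^\nu \lra \cC_i$ from a smooth big open subset. We polarize $P_i$ by the pull-back of $H$.

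{\em Step 3: negativity.} Let $Z = \sum z_iE_i$ be non-zero and effective. Let $T$ be the intersection of $V$ with $n-2$ general members of a very ample multiple of $H$. This is a normal surface that meets $E$ only inside $Y^\circ$, where $Z$ is $\Q$-Cartier. The non-zero divisor $Z|_T$ is supported on curves contracted by the proper generically finite morphism from $T$ to its image in $X'$. It therefore has negative self-intersection, that is,
$$
\sum_i z_i\,(Z \cdot E_i \cdot H^{n-2}) < 0.
$$
The degree of $\psi_i^*\cO_\cV(Z)$ is a positive multiple of $Z \cdot E_i \cdot H^{n-2}$. Hence (N) holds.

{\em Step 4: the filtration.} The substack $\cV$ is cut out transversally by $r$ functions. The conormal and residue sequences are therefore
\begin{gather*}
0 \lra \cO_\cV^{\,r} \lra \Omega_\cY(\log \cE)|_\cV \lra \Omega_\cV(\log \cC) \lra 0,\\
0 \lra \Omega_{\cC_i^\nu}(\log \cC_i') \lra \Omega_\cV(\log \cC)|_{\cC_i^\nu} \lra \cO_{\cC_i^\nu} \lra 0.
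\end{gather*}
They give the required filtration, with $\cW_i$ the pull-back of $\Omega_{\cC_i^\nu}(\log \cC_i')$.

We check that $\cW_i$ is the orbifold cotangent sheaf of $(B_i,\Delta_i)$. Over a prime divisor $\{w = 0\}$ of $B_i$, the stack $\cC_i^\nu$ has a coordinate $y$ with $w = y^m$. Since $K_{\cC_i^\nu}+\cC_i'$ is the pull-back of $K_{B_i}+\Delta_i$, the coefficient $a$ of this divisor in $\Delta_i$ is $1$ if $\{y = 0\} \subseteq \cC_i'$, and is $1-1/m$ otherwise. In the first case $w^{-a}dw$ is a unit multiple of $dy/y$, and in the second it is a unit multiple of $dy$, as required.

In Case I, the divisor $\Delta_i$ is reduced, and $K_{B_i}+\Delta_i \sim 0$ because $E_i$ lies over a point. Thus $\cW_i = \Omega_{P_i^\circ}(\log \Delta_i)$ has degree zero and contains $\Omega_{P_i^\circ}$. By \ref{cite}(iv), it has no quotient of negative degree, so it is semistable.

In Case II, the divisor $K_{B_i}+\Delta_i$ is ample and proportional to the polarization. So $\cW_i$ has positive degree, and it is semistable by \ref{cite}(iv).
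\end{proof}

The following theorem contains the substance of Theorem B. It imposes no condition on the canonical divisor of $X$ itself.

\begin{thm}
\label{neg}
Let $X = \Spec R$ satisfy the hypothesis of Proposition {\rm \ref{build}}. Then, for general $s$, no non-zero element of $\tau(R_s)$ has a uniform test exponent.
\end{thm}

\begin{proof}
Take $g$ and a frame as in Proposition \ref{build}. By \ref{cite}(v), we can choose, for each $i$, a very ample multiple of the polarization and a smooth complete intersection curve $\Gamma_i \subseteq P_i^\circ$ on which $\cW_i$ is semistable. In case (II), $\cW_i|_{\Gamma_i}$ is ample. In case (I), choose also a projective resolution of $P_i$ that is an isomorphism over $P_i^\circ$.

All these objects, together with the filtrations and the inclusions $\Omega_{P_i^\circ} \subseteq \cW_i$, are defined over a finitely generated $\Z$-subalgebra $A'$ of $\C$ containing $A$. We shrink $\Spec A'$ so that the following hold on every geometric fibre.
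\begin{itemize}
\item The conditions in \ref{frame}(i)--(iii) hold, and $g$ is a non-zero element whose non-vanishing locus is smooth. These are constructible conditions.
\item Condition (N) holds. It depends only on the finitely many degrees of the line bundles $\psi_i^*\cO_\cV(\cC_j)$ on the curves $\Gamma_i$, and these are constant.
\item Each triple $(P_i,\cW_i,\Gamma_i)$ satisfies hypothesis (I) or (II) of Lemma \ref{bundles}. Here we use the openness of semistability and of ampleness for a vector bundle on a family of smooth projective curves.
\end{itemize}

Consider a geometric fibre over a closed point. The bundle $\psi_i^*T_\cY(-\log \cE)^{\otimes j}$ has a filtration whose quotients are direct sums of bundles $(\cW_i^\vee)^{\otimes h}$ with $0 \leq h \leq j$. By Lemma \ref{bundles}, the frame on this fibre is semipositive.

A general closed point $s$ of $\Spec A$ lifts to a closed point of $\Spec A'$. Thus Theorem \ref{key} applies to $R_s \otimes_{\kappa(s)} \overline{\kappa(s)}$, where $\kappa(s)$ is the finite residue field. Choose $n$ with $g^n \in \tau(R_s)$. Each element of $D(R_s)$ extends to a differential operator over $\overline{\kappa(s)}$. Hence $g^n \notin D(R_s)g^N$ for large $N$, and Theorem A completes the proof.
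\end{proof}

\begin{proof}[Proof of Theorem B]
(i) If $X$ is of klt type, then $R_s$ is strongly F-regular for general $s$, by \cite{Hara} and \cite{Tak}. Apply Lemma \ref{known}(i).

(ii) Let $X_1 = \Proj \bigoplus_{n \geq 0} \cO_X(-nK_X)$. This is a normal variety, the morphism $X_1 \lra X$ is small and birational, and $-K_{X_1}$ is $\Q$-Cartier and ample over $X$. When $X$ is $\Q$-Gorenstein, $X_1 = X$.

Suppose that $X_1$ were log terminal. Let $\Delta_1$ be $1/m$ times a general member of $|-mK_{X_1}|$, for a large and divisible $m$. Then $(X_1,\Delta_1)$ is klt and $K_{X_1}+\Delta_1 \sim_\Q 0$. The image of $\Delta_1$ would make $X$ of klt type, contrary to assumption.

So $X_1$ is not log terminal, and Theorem \ref{neg} applies. If $X$ is $\Q$-Gorenstein, then $R_s$ is normal and $\Q$-Gorenstein for general $s$, and the last assertion follows from Remark \ref{big}.
\end{proof}

We end by collecting the consequences.

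\begin{cor}
\label{final}
Let $X = \Spec R$ be as in Theorem B. The following statements are equivalent:
\begin{enumerate}
\item $X$ is of klt type;
\item for a dense set of closed points $s$, every test element of $R_s$ has a uniform test exponent;
\item for a dense set of closed points $s$, tight closure commutes with localization for all $R_s[t]$-modules;
\item for a dense set of closed points $s$, the ring $R_s$ is a simple $D(R_s)$-module;
\item for a dense set of closed points $s$, the ring $R_s$ has a module-finite strongly $F$-regular extension domain.
\end{enumerate}
Moreover, they all hold if $R_s$ has finite $F$-representation type for a dense set of closed points $s$.
\end{cor}

\begin{proof}
If (i) holds, then $R_s$ is strongly $F$-regular for general $s$. This gives (v), and also $\tau(R_s) = R_s$. Statements (ii)--(iv) then follow from Lemma \ref{known}(i) and Theorem A.

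Conversely, by Theorem A and Lemma \ref{known}, each of (ii)--(v), and also the final hypothesis, implies that some non-zero element of $\tau(R_s)$ has a uniform test exponent for a dense set of $s$. A dense set meets the open set provided by Theorem B(ii), so $X$ must be of klt type.
\end{proof}

\end{document}
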